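\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}

\numberwithin{equation}{theorem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{An obstruction to domination by smooth plane curves over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}

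\maketitle

Throughout, $k$ is an algebraically closed field of any characteristic, and a \emph{curve} is smooth, projective and connected over $k$.
Few curves embed in the plane, but many more are \emph{dominated} by a smooth plane curve, that is, receive a nonconstant morphism from one.
In characteristic $0$, for instance, the hyperelliptic curve $y^2 = f(x)$ with $\deg f = 2g+2$ is dominated by $y^{2g+2} = f(x)$, so every curve of genus at most $3$ has this property.

It is a folklore question whether all curves have it. The fields $\overline{\QQ}$ and $\overline{\FF}_p$ pose a particular difficulty. Since the degree of the plane curve is unbounded, the dominated curves form a countable union of constructible sets in moduli, and over a countable field such a union can contain every closed point even if each set is small. This does happen in a neighboring problem: Bogomolov and Tschinkel \cite{bt} showed that for $p>3$, every curve over $\overline{\FF}_p$ is dominated by an \'etale cover of any given hyperelliptic curve of genus at least $2$.

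We show that the answer is negative over every field. We know of no earlier published counterexample. The closest earlier work concerns rational functions of small degree on a curve lying in a surface. For plane curves their degrees were studied by Greco and Raciti \cite{gr}; their extension to the surface was studied by Serrano \cite{serrano} and Paoletti \cite{paoletti}; and the vector bundle method of Reider \cite{reider} and Lazarsfeld \cite{lazarsfeld} handles both problems. Our Lemma~\ref{L:lift} is a standard consequence of that method. What we add is a way to use it uniformly in the degrees of the plane curve and of the covering.

The main result (Theorem~\ref{T:main}) is a genus bound. If a curve of genus $g$ is dominated by a smooth plane curve, and has a map of degree $a$ to $\PP^1$ whose scrollar invariants lie between $2$ and $b$, then
\[
2g-2 < \frac{(ab-1)^2}{(a-1)(b-1)}.
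\]
For large $a$ and $b$, this allows about half of the genus that is possible for an arbitrary curve. It gives an explicit counterexample of genus $30$ over each prime field, such as
\[
x^7(y^6-1) = y^6+1
\]
over $\QQ$, and counterexamples over $k$ of every genus $g \geq 32$. The obstruction is Zariski open on the Hurwitz space. In characteristic $0$, it applies to the general $a$-gonal curve whenever $g \geq 64$ and $4 \leq a \leq g/6+1$ (Corollary~\ref{C:balanced}).

We also settle the question for curves of large degree on a fixed smooth projective variety $S$ of dimension at least $2$. For $m \gg 0$, a complete intersection curve cut out on $S$ by hypersurfaces of degree $m$ is dominated by a smooth plane curve if and only if $S \cong \PP^2$ (Theorem~\ref{T:sections}). Our method does not reach a Zariski open subset of the full moduli space of curves; see Question~\ref{Q:general}.

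\section{Coverings and scrollar invariants}

This section collects some elementary facts about finite morphisms of curves.

\begin{lemma} \label{L:RH}
Let $C$ be a curve of genus $g$ which is dominated by a smooth plane curve of degree $d$. Then there are a smooth plane curve $Y$ of degree $d$ and a finite separable morphism $\pi: Y \to C$. Its degree $n$ satisfies $n(2g-2) < d^2$.
\end{lemma}
\begin{proof}
In characteristic $p$, a nonconstant morphism $Y_0 \to C$ factors as a relative Frobenius $Y_0 \to Y_0^{(p^j)}$ followed by a separable morphism. If $Y_0$ is a smooth plane curve of degree $d$, then so is $Y_0^{(p^j)}$. The Riemann--Hurwitz formula gives $n(2g-2) \leq d(d-3)$.
\end{proof}

\begin{defn} \label{D:scrollar}
Let $u: C \to \PP^1$ be a morphism of degree $a \geq 2$ from a curve of genus $g$. Since $h^0(\calO_C) = 1$, we can write
\[
u_* \calO_C \cong \calO \oplus \calO(-b_1) \oplus \cdots \oplus \calO(-b_{a-1}), \qquad b_i \geq 1.
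\]
We call the $b_i$ the \emph{scrollar invariants} of $u$. (Some authors use this name for $b_i-2$.) Euler characteristics give $g = \sum_i (b_i-1)$. We say that $u$ is \emph{balanced} if any two $b_i$ differ by at most $1$.

The $b_i$ all lie in the interval $[2,b]$ if and only if
\[
h^0(C, u^*\calO(1)) = 2, \qquad h^1(C, u^*\calO(b-1)) = 0.
\]
By semicontinuity, this is an open condition in families of coverings.
\end{defn}

\begin{defn}
A divisor on $\PP^1 \times \PP^1$ has \emph{type $(a,b)$} if it belongs to $|\calO(b,a)|$, so that it has degree $a$ over the first factor. Its arithmetic genus is $(a-1)(b-1)$.
\end{defn}

\begin{lemma} \label{L:quadric}
Let $C_0 \subset \PP^1 \times \PP^1$ be an integral divisor of type $(a,b)$ with $a,b \geq 2$, whose normalization $C$ has genus $(a-1)(b-1) - \delta$. Then the scrollar invariants of the first projection $u: C \to \PP^1$ lie in $[b-\delta, b]$.
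\end{lemma}
\begin{proof}
Pushing forward $0 \to \calO(-b,-a) \to \calO \to \calO_{C_0} \to 0$ along the first projection shows that the direct image of $\calO_{C_0}$ is an extension of $\calO(-b)^{\oplus(a-1)}$ by $\calO$. Its twist by $\calO(b-1)$ has no $H^1$. It has finite colength in $u_*\calO_C$, so $H^1(\PP^1, (u_*\calO_C)(b-1)) = 0$ as well. Hence $b_i \leq b$ for all $i$. The lower bound follows because $\sum_i (b-b_i) = \delta$.
\end{proof}

\begin{lemma} \label{L:existence}
For $a,b \geq 5$ and $0 \leq \delta \leq 4$, there is an integral divisor of type $(a,b)$ whose normalization has genus $(a-1)(b-1)-\delta$.
\end{lemma}
\begin{proof}
Let $Z$ be a set of $\delta$ points on the diagonal of $\PP^1 \times \PP^1$. For $s,t \geq 2$, the sequence
\[
0 \to \calO(s-1,t-1) \to \calI_Z(s,t) \to \calO_{\PP^1}(s+t-\delta) \to 0
\]
shows that $\calI_Z(s,t)$ is globally generated. Let $E$ be the exceptional divisor of the blowup along $Z$. Then $\calO(s,t)(-E)$ is globally generated and $\calO(s+1,t+1)(-E)$ is very ample. Therefore
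\[
\calO(b,a)(-2E) = \calO(3,3)(-E) \otimes \calO(b-3,a-3)(-E)
\]
is very ample. By Bertini's theorem and adjunction, a general member of this linear system is a curve of the required genus. Its image in $\PP^1 \times \PP^1$ is the desired divisor.
\end{proof}

\section{Lifting functions from a curve to a surface}

Here we recall the vector bundle argument of \cite{reider, lazarsfeld}, in a form which is valid in all characteristics.

\begin{notation} \label{N:surface}
In this section and the next, $X$ is a smooth projective connected surface over $k$. If $k$ has positive characteristic, we assume that $X$ has Kodaira dimension at most $0$. Theorems~\ref{T:main} and~\ref{T:sections} use only the case $X = \PP^2$.
\end{notation}

\begin{lemma} \label{L:bogomolov}
Let $\calF$ be a vector bundle of rank $2$ on $X$ whose Chern classes satisfy $c_1^2 > 4c_2$. Then there is an exact sequence
\[
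0 \to \calO(N) \to \calF \to \calI_W(c_1-N) \to 0
\]
in which $W$ is finite, and $2N-c_1$ has positive square and positive degree on every ample divisor.
\end{lemma}
\begin{proof}
This is due to Bogomolov \cite{bogomolov} in characteristic $0$ and to Shepherd-Barron \cite{sb} in positive characteristic.

For $X = \PP^2$, we recall the classical direct proof. By Riemann--Roch, $\chi(\calF^\vee \otimes \calF) = 4 + c_1^2 - 4c_2 > 4$. If $\calF$ were slope stable, we would have $\Hom(\calF,\calF) = k$ and $\Hom(\calF,\calF(-3)) = 0$, and Serre duality would give $\chi(\calF^\vee \otimes \calF) \leq 1$. So $\calF$ has a saturated subsheaf $\calO(N)$ with $\deg(2N-c_1) \geq 0$. This gives the exact sequence, and $(2N-c_1)^2 = c_1^2 - 4c_2 + 4\length W > 0$.
\end{proof}

\begin{defn} \label{D:height}
Let $Y \subset X$ be a curve with $Y^2 > 0$; it is then nef. The \emph{height} of a rational function $F \in k(X)$ is
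\[
\hgt(F) := \frac{\divi_\infty(F) \cdot Y}{Y^2},
\]
where $\divi_\infty$ denotes the divisor of poles. Constants have height $0$, and $\hgt(F+G) \leq \hgt(F) + \hgt(G)$. If $Y \subset \PP^2$ has degree $d$ and $F$ is a ratio of coprime forms of degree $e$, then $\hgt(F) = e/d$.

A \emph{lift} of $f \in k(Y)$ is a function $F \in k(X)$ which is regular at the generic point of $Y$ and restricts to $f$. We write $\deg f$ for the degree of the divisor of poles of $f$.
\end{defn}

We will often use, without comment, that $\xi(1-\xi)$ is strictly increasing for $\xi \in [0,1/2]$.

\begin{lemma} \label{L:lift}
Let $Y \subset X$ be a curve and let $f \in k(Y)$ satisfy $4\deg f < Y^2$. Then $f$ has a lift $F$ such that
\[
\hgt(F) < \frac12, \qquad \hgt(F)\bigl(1-\hgt(F)\bigr) \leq \frac{\deg f}{Y^2}.
\]
\end{lemma}
\begin{proof}
We may assume that $f$ is nonconstant. Write $f = s_0/t_0$, where the sections $s_0,t_0$ generate $f^*\calO(1)$. The kernel $\calF$ of the surjection $(s_0,t_0): \calO_X^{\oplus 2} \to f^*\calO(1)$ is a vector bundle with $c_1 = -Y$ and $c_2 = \deg f$. Apply Lemma~\ref{L:bogomolov}, and put $M := -N$ and $\eps := (M \cdot Y)/Y^2$.

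Both $Y$ and $2N-c_1 = Y-2M$ lie in the positive cone. Their intersection number is thus positive, which says that $\eps < 1/2$. The Hodge index theorem gives $M^2 \leq \eps^2 Y^2$, so
\[
\deg f = c_2 = M \cdot (Y-M) + \length W \geq \eps(1-\eps)Y^2.
\]

The inclusion $\calO(-M) \to \calF \to \calO_X^{\oplus 2}$ is given by a nonzero pair $(t,-s)$ of sections of $\calO(M)$ satisfying $t s_0 = s t_0$ on $Y$. A nonzero section of $\calO(M)$ cannot vanish on $Y$, because $Y$ is nef and $(M-Y) \cdot Y < 0$. So one of $s,t$ has nonzero restriction to $Y$, and the relation shows that both do. Hence $F := s/t$ is a lift of $f$. Since $\divi_\infty(F) \leq \divi(t)$, we have $0 \leq \hgt(F) \leq \eps$, and the two inequalities follow.
\end{proof}

\section{Lifting equations}

Lifts of small height satisfy the same equations of low degree as the functions they lift. The reason is the following analogue of Liouville's inequality.

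\begin{lemma} \label{L:liouville}
Let $Y \subset X$ be a curve with $Y^2 > 0$. If $G \in k(X)$ is a lift of $0$ and $\hgt(G) < 1$, then $G = 0$.
\end{lemma}
\begin{proof}
If $G \neq 0$, then $\divi_\infty(G)$ is linearly equivalent to an effective divisor containing $Y$. As $Y$ is nef, this forces $\hgt(G) \geq 1$.
\end{proof}

\begin{lemma} \label{L:equations}
Let $Y \subset X$ be a curve, let $\varphi: Y \to \PP^r$ be a nonconstant morphism, and put $\ell := \deg \varphi^*\calO(1)$. Suppose that $D \geq 3$ is an integer with
\[
\ell < \frac{D-1}{D^2}\, Y^2.
\]
Then $\varphi$ extends to a rational map $\Phi: X \dashrightarrow \PP^r$ with the following properties.
\begin{enumerate}
\item[(a)]
It is given by a linear subsystem of some $|M|$ without fixed components, and $\eps := (M \cdot Y)/Y^2$ satisfies $\eps < 1/D$ and $\eps(1-\eps) \leq \ell/Y^2$.
\item[(b)]
Every form of degree at most $D$ which vanishes on $\varphi(Y)$ vanishes on the image of $\Phi$.
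\end{enumerate}
\end{lemma}
\begin{proof}
Choose coordinates so that $\varphi = (1:f_1:\cdots:f_r)$, and let $V$ be the $k$-span of $1,f_1,\dots,f_r$. Every $f \in V$ has degree at most $\ell$. By Lemma~\ref{L:lift}, it has a lift $\tilde f$ whose height $\xi < 1/2$ satisfies
\[
\xi(1-\xi) \leq \frac{\ell}{Y^2} < \frac1D\Bigl(1-\frac1D\Bigr).
\]
Thus $\xi < 1/D \leq 1/3$. For $f,h \in V$ and $c \in k$, the function $\tilde f + c\tilde h - \widetilde{f+ch}$ is a lift of $0$ of height less than $1$. By Lemma~\ref{L:liouville}, the map $f \mapsto \tilde f$ is therefore $k$-linear. Likewise $\tilde 1 = 1$.

Put $\Phi := (1:\tilde f_1:\cdots:\tilde f_r)$, and let $M$ be the least upper bound of the divisors $\divi_\infty(\tilde f_i)$. Since $k$ is infinite, $M = \divi_\infty(\tilde f)$ for a general $f \in V$. This proves (a).

If $P$ is a form as in (b), then $P(1,\tilde f_1,\dots,\tilde f_r)$ is a lift of $0$ with poles bounded by $DM$. Its height is at most $D\eps < 1$, so it vanishes by Lemma~\ref{L:liouville}.
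\end{proof}

\begin{cor} \label{C:extend}
Let $C \subset \PP^r$ be a curve of genus $g$ which is cut out set-theoretically by forms of degree at most $D$, where $D \geq 3$. Suppose that
\[
2g-2 > \frac{D^2}{D-1} \deg C.
\]
If $Y \subset X$ is a curve with $K_X \cdot Y \leq 0$, then every nonconstant morphism $\pi: Y \to C$ extends to a morphism $X \to C$.
\end{cor}
\begin{proof}
Relative Frobenius morphisms of $Y$ extend to $X$. Replacing $(X,Y)$ by a Frobenius twist, we may thus assume that $\pi$ is separable, say of degree $n$. By adjunction and Riemann--Hurwitz,
\[
Y^2 \geq 2g(Y)-2 \geq n(2g-2) > \frac{D^2}{D-1}\, n \deg C.
\]
Lemma~\ref{L:equations} extends $\pi$ to a rational map $X \dashrightarrow C$. This is a morphism because $g > 0$.
\end{proof}

\begin{cor} \label{C:sextics}
Let $C \subset \PP^3$ be a smooth complete intersection of two sextic surfaces. Then $C$ is not dominated by any smooth curve on a del Pezzo, smooth projective toric, K3, Enriques or abelian surface.
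\end{cor}
\begin{proof}
Here $2g-2 = 8\deg C$ and $8 > 36/5$, so Corollary~\ref{C:extend} applies with $D = 6$. On each of the listed surfaces, a curve $Y$ of positive genus has $K_X \cdot Y \leq 0$. (In the toric case, $-K_X$ is a sum of rational curves.) None of them maps onto $C$, since their Albanese varieties have dimension at most $2$ and $g = 145$.
\end{proof}

\section{A calculation on one member of a pencil}

From now on the ambient surface is $\PP^2$. We show that a lift of a single function on $C$ already constrains its scrollar invariants. The lift may define a pencil whose members are reducible, and the hypothesis $b_i \geq 2$ is there to deal with this.

\begin{notation} \label{N:pencil}
In this section, $u: C \to \PP^1$ is a morphism of degree $a \geq 2$ whose scrollar invariants lie in $[2,b]$. Then $h^0(u^*\calO(1)) = 2$. In particular $u$ is separable: in characteristic $p$, a factorization through Frobenius would give $h^0(u^*\calO(1)) \geq p+1$.

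Let $Y \subset \PP^2$ be a curve of degree $d$, and let $\pi: Y \to C$ be a finite separable morphism of degree $n$.
\end{notation}

\begin{lemma} \label{L:whole fiber}
Suppose that $u \circ \pi = \rho \circ v$ for morphisms $v: Y \to \PP^1$ and $\rho: \PP^1 \to \PP^1$. Then $\pi$ maps $v^{-1}(\tau)$ onto $u^{-1}(\rho(\tau))$ for all but finitely many $\tau \in \PP^1(k)$.
\end{lemma}
\begin{proof}
Let $C' \subset C \times \PP^1$ be the reduced image of $(\pi,v)$. Its fibers $\Delta_\tau$ over the points $\tau \in \PP^1$ are linearly equivalent effective divisors on $C$. They cover $C$, so $h^0(\calO(\Delta_\tau)) \geq 2$. The support of $\Delta_\tau$ is $\pi(v^{-1}(\tau))$, which is contained in $u^{-1}(\rho(\tau))$.

Since $u \circ \pi$ is separable, so are $v$ and $C' \to \PP^1$. Hence $\Delta_\tau$ is reduced for all but finitely many $\tau$. If such a $\Delta_\tau$ omitted a point $c$ of $u^{-1}(\rho(\tau))$, then $u^*\calO(1)(-c)$ would have two independent sections. As $u^*\calO(1)$ has no base points, this would give $h^0(u^*\calO(1)) \geq 3$, a contradiction.
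\end{proof}

\begin{lemma} \label{L:bezout}
Suppose that $u \circ \pi$ has a lift $U \in k(\PP^2)$ which is a ratio of coprime forms of degree $e$. Then
\[
e(d-be) \leq n \leq \frac{ed}{a}.
\]
\end{lemma}
\begin{proof}
The second inequality holds because $an = \deg(u \circ \pi) \leq ed$.

For the first, resolve the rational map $U$ by blowing up points and take the Stein factorization. The intermediate curve is dominated by a rational surface, so it is $\PP^1$. We obtain $U = \rho(P/Q)$, where $\rho: \PP^1 \to \PP^1$ has some degree $s$, and $P,Q$ are coprime forms of degree $e_0 = e/s$. The general member of the pencil spanned by $P$ and $Q$ is integral; in any characteristic, this holds for the general fiber of a morphism $h$ from a smooth projective surface onto a curve with $h_*\calO = \calO$ \cite[Corollary~7.3]{badescu}.

Since $U$ restricts to a nonconstant function on $Y$, so does $P/Q$. Call this function $v$. Then $u \circ \pi = \rho \circ v$, and $v$ is separable of degree $an/s$. Let $Z$ be the divisor of common zeros of $P$ and $Q$ on $Y$, so that $v^*\calO(1) \cong \calO_Y(e_0)(-Z)$. It follows that
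\begin{equation} \label{eq:pullback}
\pi^*u^*\calO(b) \cong v^*\calO(sb) \cong \calO_Y(be)(-sbZ).
\end{equation}

Choose a general $\tau \in \PP^1(k)$, and let $\Gamma$ be the corresponding member of the pencil. Then $\Gamma$ is integral of degree $e_0$. It cuts out the divisor $Z+T$ on $Y$, where $T = v^{-1}(\tau)$ consists of $an/s$ distinct points outside $Z$. The fiber $u^{-1}(\rho(\tau))$ consists of $a$ distinct points, and $T$ maps onto it by Lemma~\ref{L:whole fiber}. So there is a point $c$ of this fiber whose preimage $T_c \subset T$ satisfies
\[
1 \leq \# T_c \leq \frac{n}{s}.
\]

The bundle $(u_*\calO_C)(b)$ is globally generated. Hence $u^*\calO(b)$ has a section $z$ which is nonzero at $c$ and vanishes at the other $a-1$ points of the fiber. By \eqref{eq:pullback}, there is a section of $\calO_Y(be)$ with divisor $\pi^*\divi(z) + sbZ$. Since $H^1(\PP^2,\calO(be-d)) = 0$, it is the restriction of a form $G$ of degree $be$.

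The form $G$ is nonzero at the points of $T_c \subset \Gamma$. As $\Gamma$ is integral, the scheme $\Gamma \cap \{G=0\}$ is finite, of length $be \cdot e_0$. It contains the closed subscheme of $Y$ defined by the divisor $Z + T - T_c$. Therefore
\[
be \cdot e_0 \geq \deg(Z+T) - \#T_c \geq e_0 d - \frac{n}{s}.
\]
Multiplying by $s$ gives $be^2 \geq ed-n$.
\end{proof}

\section{The genus bound}

Lemmas~\ref{L:lift} and~\ref{L:bezout} together bound $n/d^2$ from below, while Lemma~\ref{L:RH} bounds it from above. Comparing the two gives the main theorem.

\begin{theorem} \label{T:main}
Let $C$ be a curve of genus $g$ admitting a morphism $u: C \to \PP^1$ of degree $a \geq 2$ whose scrollar invariants lie in $[2,b]$, where $b$ is an integer. If $C$ is dominated by a smooth plane curve, then
\[
2g-2 < \frac{(ab-1)^2}{(a-1)(b-1)}.
\]
\end{theorem}
\begin{proof}
Choose $Y,\pi,d,n$ as in Lemma~\ref{L:RH}, and put
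\[
x := \frac{n}{d^2}, \qquad \alpha := \frac{a-1}{ab-1}, \qquad \beta := \frac{b-1}{ab-1}.
\]
Then $\alpha < 1/2$, and we have the identities $1-\alpha = a\beta$ and $1-b\alpha = \beta$. Since $2g-2 < 1/x$, it is enough to prove that $x \geq \alpha\beta$.

Suppose that $x < \alpha\beta$. Then
\[
\frac{\deg(u \circ \pi)}{Y^2} = ax < \alpha(1-\alpha) < \frac14.
\]
By Lemma~\ref{L:lift}, the function $u \circ \pi$ has a lift whose height $\eps = e/d$ satisfies $\eps < 1/2$ and $\eps(1-\eps) \leq ax$. Hence $\eps < \alpha$. Also $\eps > 0$, as the lift is nonconstant. Dividing the conclusion of Lemma~\ref{L:bezout} by $d^2$, we get
\[
\eps(1-b\eps) \leq x \leq \frac{\eps}{a}.
\]
The outer terms show that $b\eps \geq 1-1/a \geq 1/2$. The function $\xi(1-b\xi)$ is strictly decreasing for $\xi \geq 1/(2b)$, so
\[
x \geq \eps(1-b\eps) > \alpha(1-b\alpha) = \alpha\beta.
\]
This is a contradiction.
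\end{proof}

\begin{remark}
The leading term of the bound is optimal. If $C$ is itself a smooth plane curve of degree $d \geq 3$, then projection from a point of $C$ has degree $d-1$ and scrollar invariants $2,3,\dots,d-1$. In this case Theorem~\ref{T:main} reads $d^2-3d < d^2$.
\end{remark}

\begin{remark} \label{R:numerical}
Put $A := a-1$, $B := b-1$ and $\delta := AB-g$. Since $ab-1 = AB+A+B$, the inequality of Theorem~\ref{T:main} \emph{fails} exactly when
\begin{equation} \label{eq:criterion}
(A-2)(B-2) - \frac{A}{B} - \frac{B}{A} \geq 8 + 2\delta.
\end{equation}
For fixed $A \geq 3$, the left side is an increasing function of $B > 0$.
\end{remark}

\begin{cor} \label{C:explicit}
No smooth divisor of type $(6,7)$ on $\PP^1 \times \PP^1$ is dominated by a smooth plane curve. In particular, this holds for the following curves of genus $30$, defined over the prime field of characteristic $p \geq 0$:
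\[
\begin{array}{ll}
x^7(y^6-1) = y^6+1 & \text{if } p \notin \{2,3,7\}, \\
(x^7-1)(y^6+y) = 1 & \text{if } p \in \{2,3\}, \\
(x^7+x)(y^6-1) = 1 & \text{if } p = 7.
\end{array}
\]
\end{cor}
\begin{proof}
The first claim follows from Lemma~\ref{L:quadric} and Theorem~\ref{T:main}, because \eqref{eq:criterion} holds for $(A,B,\delta) = (5,6,0)$.

Each equation defines a fiber product $f(x) = h(y)$ of two self-maps of $\PP^1$, of degrees $7$ and $6$. The pairs $(f,h)$ are
\[
\Bigl(x^7, \frac{y^6+1}{y^6-1}\Bigr), \qquad \Bigl(\frac{1}{x^7-1},\ y^6+y\Bigr), \qquad \Bigl(x^7+x,\ \frac{1}{y^6-1}\Bigr).
\]
In the first case the branch loci are $\{0,\infty\}$ and $\{1,-1\}$. In the other two, one map is branched only over $\infty$ and the other is \'etale over $\infty$. So the branch loci are disjoint, and the fiber product is a smooth divisor of type $(6,7)$. It is connected because it is ample.
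\end{proof}

\begin{cor} \label{C:every genus}
For every $g \geq 32$, there is a curve of genus $g$ over $k$ which is not dominated by a smooth plane curve.
\end{cor}
\begin{proof}
Choose $(a,b)$ from the following table, and put $\delta := (a-1)(b-1)-g$.
\[
\begin{array}{c|c|c}
g & (a,b) & \delta \\ \hline
32 & (5,9) & 0 \\
33,\dots,36 & (7,7) & 0 \leq \delta \leq 3 \\
37,\dots,40 & (6,9) & 0 \leq \delta \leq 3 \\
\geq 41 & (6,\ 1+\lceil g/5 \rceil) & 0 \leq \delta \leq 4
\end{array}
\]
In each row $b-\delta \geq 2$ and \eqref{eq:criterion} holds; in the last row it suffices to check $B = 9$. Now apply Lemma~\ref{L:existence}, Lemma~\ref{L:quadric} and Theorem~\ref{T:main}.
\end{proof}

\begin{cor} \label{C:balanced}
Suppose that $g \geq 64$ and $4 \leq a \leq g/6+1$. Then no curve of genus $g$ with a balanced morphism of degree $a$ to $\PP^1$ is dominated by a smooth plane curve. In characteristic $0$, this applies to a Zariski dense open subset of the Hurwitz space of simply branched coverings of degree $a$ and genus $g$.
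\end{cor}
\begin{proof}
Put $A := a-1$ and $B := \lceil g/A \rceil \geq 6$. The scrollar invariants lie in $\{B,B+1\}$, and $\delta = AB-g \leq A-1$. We check \eqref{eq:criterion}.

For $A = 3,4,5,6$ we have $B \geq 22,16,13,11$ respectively, and \eqref{eq:criterion} holds at these values with $\delta = A-1$. Now suppose that $A \geq 7$. If $B = 6$, then $\delta = 0$ and the left side of \eqref{eq:criterion} exceeds $17$. If $B \geq 7$, then the left side minus the right side is at least
\[
5(A-2) - \frac{A}{7} - \frac{7}{A} - (2A+6) = \frac{20A}{7} - 16 - \frac{7}{A} > 0.
\]
The last assertion follows from Ballico's theorem \cite{ballico} that the general covering is balanced.
\end{proof}

\section{Curves of large degree on a fixed variety}

We finish by showing that domination of a single complete intersection curve of large degree characterizes the plane.

\begin{theorem} \label{T:sections}
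Let $S \subset \PP^r$ be a smooth connected projective variety of dimension $s \geq 2$. There is an integer $m_0$ with the following property. Let $m \geq m_0$, and let $C$ be a smooth complete intersection of $S$ with $s-1$ hypersurfaces of degree $m$. Then $C$ is dominated by a smooth plane curve if and only if $S \cong \PP^2$.
\end{theorem}
\begin{proof}
If $S \cong \PP^2$, then $C$ is a smooth plane curve. For the converse, let $L$ be the hyperplane class and put $\kappa := (K_S \cdot L^{s-1})/L^s$. By adjunction, the genus $g$ of $C$ satisfies
\[
2g-2 = \bigl((s-1)m+\kappa\bigr)\deg C.
\]
Fix $D \geq 3$ such that $S$ is cut out by forms of degree at most $D$. Below, ``$m$ large'' refers to a bound depending only on $S \subset \PP^r$. In particular we may assume that $g \geq 2$.

Suppose first that $s \geq 3$. For $m$ large, $C$ is cut out by forms of degree at most $m$, and $(s-1)m+\kappa > m^2/(m-1)$. By Corollary~\ref{C:extend}, a nonconstant morphism from a smooth plane curve to $C$ would extend to $\PP^2$. This is impossible.

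Now let $s = 2$ and put $\lambda := L^2$. Suppose that $C$ is dominated by a smooth plane curve, and choose $Y,\pi,d,n$ as in Lemma~\ref{L:RH}. Then
\begin{equation} \label{eq:RH surface}
m(m+\kappa)\,n\lambda < d^2.
\end{equation}
The composite $Y \to C \to \PP^r$ has degree $\ell = mn\lambda < d^2/(m+\kappa)$. For $m$ large, Lemma~\ref{L:equations} extends it to a rational map $\Phi: \PP^2 \dashrightarrow S$. This map is given by forms of degree $e = \eps d > 0$ with no common factor, where
\begin{equation} \label{eq:eps surface}
\eps < \frac13, \qquad \eps(1-\eps) < \frac{1}{m+\kappa}.
\end{equation}
The closure of its image contains $C$, and cannot equal $C$ because $g > 0$. So $\Phi$ is dominant, of some degree $N$.

Blow up points to make $\Phi$ a morphism. Let $H$ be the pullback of a line, and let $E_j$ be the total transforms of the exceptional curves. They are effective and pairwise orthogonal, with $E_j^2 = -1$ and $H \cdot E_j = 0$. If $Y'$ is the strict transform of $Y$, then
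\[
\Phi^*L = eH - \sum_j \mu_j E_j, \qquad Y' = dH - \sum_j \nu_j E_j,
\]
where the $\mu_j$ are nonnegative integers, and $\nu_j \in \{0,1\}$ because $Y$ is smooth. Pushing forward the inequality $\Phi^*C \geq Y'$ gives $N \geq n$. Computing $(\Phi^*L)^2$ and $\Phi^*L \cdot Y'$, we find
\[
n\lambda \leq N\lambda = e^2 - \sum_j \mu_j^2, \qquad
ed - mn\lambda = \sum_j \mu_j\nu_j \leq \sum_j \mu_j^2 \leq e^2 - n\lambda.
\]
Consequently
\begin{equation} \label{eq:squeeze}
e(d-e) \leq (m-1)\,n\lambda \leq (m-1)e^2.
\end{equation}

We first deduce that $\kappa < 0$. The outer terms of \eqref{eq:squeeze} give $\eps \geq 1/m$. Hence
\[
\frac{m-1}{m^2} \leq \eps(1-\eps) \leq \frac{(m-1)\,n\lambda}{d^2},
\]
that is, $d^2 \leq m^2 n\lambda$. Together with \eqref{eq:RH surface}, this gives $\kappa < 0$.

We next show that $S$ has Picard number $1$ if $m$ is large. Put $\theta := (N\lambda)^{-1}\sum_j \mu_j^2$. By \eqref{eq:squeeze} and \eqref{eq:eps surface},
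\[
1+\theta = \frac{e^2}{N\lambda} \leq \frac{e^2}{n\lambda} \leq \frac{(m-1)\eps}{1-\eps} < \frac{m-1}{(m+\kappa)(1-\eps)^2},
\qquad \eps < \frac{3}{2(m+\kappa)}.
\]
Thus $\theta \to 0$ as $m \to \infty$, uniformly in $C$, $Y$ and $\pi$.

By the Hodge index theorem, $q(R) := 2(R \cdot L)^2/\lambda - R^2$ is a positive definite quadratic form on the space $N^1(S)_\RR$ of real numerical divisor classes. Since $L$ is ample, there is a constant $c$, depending only on $(S,L)$, such that $cL \pm R$ is nef whenever $q(R) = 1$.

Suppose that $\dim N^1(S)_\RR \geq 2$. Then we can find $R$ with $q(R) = 1$ and $\Phi^*R \cdot H = 0$. Write $\Phi^*R = -\sum_j \gamma_j E_j$. Intersecting the nef classes $\Phi^*(cL \pm R)$ with $E_j$ gives $|\gamma_j| \leq c\mu_j$. Therefore
\[
-R^2 = \frac1N \sum_j \gamma_j^2 \leq c^2\lambda\theta, \qquad
|R \cdot L| = \frac1N \Bigl|\sum_j \gamma_j\mu_j\Bigr| \leq c\lambda\theta.
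\]
It follows that $1 = q(R) \leq c^2\lambda(2\theta^2+\theta)$, which is false for $m$ large.

So $S$ has Picard number $1$, and $K_S$ is numerically equivalent to $\kappa L$ with $\kappa < 0$. Thus $-K_S$ is ample. In every characteristic, the only smooth del Pezzo surface of Picard number $1$ is $\PP^2$ \cite[\S III.3]{kollar}.
\end{proof}

\section{Further questions}

Several natural cases lie outside the range of our inequalities.

\begin{question} \label{Q:general}
For large $g$, is there a nonempty Zariski open subset of the moduli space of curves of genus $g$ containing no curve dominated by a smooth plane curve?
\end{question}

\begin{remark}
A general curve has no nonconstant function of degree less than $g/2+1$. If $\pi: Y \to C$ is close to being \'etale, Lemma~\ref{L:lift} need not apply to any nonconstant function pulled back from such a curve. The range of Corollary~\ref{C:balanced} can nevertheless be enlarged. For example, \eqref{eq:criterion} holds for $B = 3$, $\delta = 0$ and $A \geq 16$, which corresponds to balanced coverings of degree $g/3+1$.
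\end{remark}

\begin{question}
Is every trigonal curve dominated by a smooth plane curve? Theorem~\ref{T:main} gives no information here, as \eqref{eq:criterion} never holds for $A = 2$.
\end{question}

\begin{question}
What is the least genus of a curve which is not dominated by a smooth plane curve? In characteristic $0$, it lies between $4$ and $30$.
\end{question}

\end{document}
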